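# A converse to Tamarkin's non-displaceability theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tamarkin's theorem says that two compact subsets of a cotangent bundle cannot be displaced from each other if they carry sheaves joined by a non-torsion morphism. We extend the criterion to twisted sheaves of spectra and prove that it then becomes necessary and sufficient for stable non-displaceability. When the criterion fails, we construct a displacing Hamiltonian isotopy. The compact sets are arbitrary.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $n\ge1$, and let $A,B\subset T^*M$ be compact. The pair $(A,B)$ is *displaceable* if $A\cap\varphi(B)=\emptyset$ for some compactly supported Hamiltonian diffeomorphism $\varphi$. It is *stably displaceable* if $(A\times 0_{\mathbb T^r},B\times 0_{\mathbb T^r})$ is displaceable in $T^*(M\times\mathbb T^r)$ for some $r\geq 0$. A connected open manifold has a function without critical points, so over such a base every compact pair is displaceable.

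### Known results

Tamarkin [Ta] proved that a non-torsion morphism between sheaves microsupported in $A$ and $B$ obstructs displacement; see Guillermou–Schapira [GS, Theorem 6.2, Corollary 6.3]. Pulling back to $M\times\mathbb T^r$ shows that it also obstructs stable displacement. The main later refinements are the following.

* Asano–Ike [AI1] obtained lower bounds for displacement energy. The theory was extended to Hamiltonian homeomorphisms and to the spectral metric in [AI2, GV].
* Ike–Kuwagaki [IK] extended the separation theorem to non-compact objects.
* Asano [As] characterized heaviness for certain partial quasi-states by non-torsion morphisms. A Floer-theoretic characterization of heaviness is due to Mak–Sun–Varolgunes [MSV].

None of these results produces a displacement when the obstruction vanishes. Displacements are known for special sets, notably non-Lagrangian and nowhere coisotropic submanifolds [LS2, P1, Gü]. To my knowledge, no converse for general compact sets was known.

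### New results

We use sheaves of spectra. Let $\mathcal T(M)$ be Tamarkin's category of sheaves on $M\times\mathbb R$. It has translations $T_c$ and natural maps $\tau_c:\mathrm{id}\to T_c$ for $c\ge0$. Let $\mathcal T_A(M)$ consist of the objects whose microsupport in $\{\tau>0\}$ lies in $\{(x,\xi/\tau)\in A\}$. A morphism $f$ is *torsion* if $\tau_c f=0$ for some $c$.

A fibration $P\to M$ defines twisted versions $\mathcal T_A(M;P)$, described in §2. If $P$ is a covering, their objects are ordinary sheaves on $P\times\mathbb R$. Write $\widehat{\mathcal T}_A(M)$ when $P$ is the based path fibration, which plays the role of a contractible universal cover.

**Theorem.** *The following are equivalent.*

*(a) The pair $(A,B)$ is not stably displaceable.*

*(b) There is a non-torsion morphism $F\to G$ with $F\in\widehat{\mathcal T}_A(M)$ and $G\in\widehat{\mathcal T}_B(M)$.*

*(c) For some fibration $P\to M$, there is a non-torsion morphism $F\to G$ with $F\in\mathcal T_A(M;P)$ and $G\in\mathcal T_B(M;P)$.*

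The implication (b)⇒(c) is trivial. The implication (c)⇒(a) extends Tamarkin's theorem by the usual method, and its proof works equally for modules over a ring. The main new statement is (a)⇒(b).

**Corollary 1.** *Suppose that $M$ is aspherical, or that $A$ is the zero section. Then $(A,B)$ is stably displaceable if and only if every morphism from $\mathcal T_A(M)$ to $\mathcal T_B(M)$ is torsion.*

Thus no twisting is needed in these cases. The theorem also has consequences that do not mention sheaves.

**Corollary 2.** *Let $M'\to M$ be a finite connected covering. Then $(A,B)$ is stably displaceable if and only if its preimage in $T^*M'$ is.*

**Corollary 3.** *Let $A_1,A_2$ be disjoint compact sets. If $(A_1,B)$ and $(A_2,B)$ are stably displaceable, so is $(A_1\cup A_2,B)$. In particular, a finite disjoint union of compact sets, each stably displaceable from itself, is stably displaceable from itself.*

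Stabilization cannot be omitted. The graph of a non-closed $1$-form on $S^2$ has non-zero self-intersection, but its product with $0_{S^1}$ is displaceable [LS2, P1]. I obtain no bound on $r$ or on the displacement energy. I do not know whether twisting and spectra can be avoided in general.

### Method

Torsion implies the vanishing of a stable cohomotopy class of a finite-dimensional action function (§4). We realize this vanishing by an actual map (§5). That map yields a loop of generating functions whose suspension gives the displacement (§6).

The colimit in §4 is a discrete variant of Kuo's wrapping formula [Ku, KSZ], and its test sets are lenses as in [GV]. The action function follows the broken-trajectory method of Chaperon and Laudenbach–Sikorav [LS1]. Suspending loops to obtain stable displacements is an idea from Hofer geometry [P2]. A different passage from sheaves of spectra to generating functions, for a fixed smooth Legendrian, is due to Courte–Shende [CS].

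## 2. Sheaf-theoretic background

Let $\mathrm{Sh}(Y)$ be the $\infty$-category of sheaves of spectra on $Y$. For locally closed $Z$, let $1_Z$ be the constant sheaf on $Z$ with stalk the sphere spectrum, extended by zero.

For a manifold $X$, the category $\mathcal T(X)\subset\mathrm{Sh}(X\times\mathbb R)$ consists of the $F$ for which $F\star1_{[0,\infty)}\to F$ is an isomorphism. Here $\star$ is convolution in the variable $t\in\mathbb R$. The map $\tau_c$ is induced by $1_{[0,\infty)}\to1_{[c,\infty)}$.

We use the six operations [Vo] and three standard facts. The classical proofs of these facts apply to spectra through the deformation lemma of [RS]; see [Ku, KSZ] for this setting. The implication (a)⇒(b) uses only the first.

**(F1) Microsupport test** [KS, Proposition 5.1.1]. Work in coordinates $(x,t)\in\mathbb R^n\times\mathbb R$. Fix a point $z_0$, a vector $p\in\mathbb R^n$, and $h,\epsilon>0$. Put
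$$l(x,t)=t+\langle p,x\rangle,\qquad \mathcal C=\{l\le-h|x|\},\qquad \Sigma_z=(z+\mathcal C)\cap\{l>l(z_0)-\epsilon\}.$$
If $\Gamma_c(\Sigma_z;F)=0$ for all $z$ near $z_0$, then $(z_0;p,1)\notin SS(F)$.

**(F2) Separation** ([Ta], [GS, §§3–4]). For closed $C\subset T^*X$, the subcategory $\mathcal T_C(X)$ is closed under limits and colimits. Let $F\in\mathcal T_C(X)$ and $G\in\mathcal T_{C'}(X)$. If $C,C'$ are proper over $X$, the internal Hom $\mathcal H(F,G)$ lies in $\mathcal T_{C'-C}(X)$, where the difference is fibrewise. If $C,C'$ are compact and disjoint, then $\mathrm{Hom}(F,G)=0$.

**(F3) Quantization** [GKS, Ku, KSZ]. A Hamiltonian $H$ that is constant at infinity has a kernel in $\mathcal T(X\times X)$, microsupported on the graph of its time-one map $\varphi_H$. The associated functor $\Phi_H$ sends $\mathcal T_C$ to $\mathcal T_{\varphi_H(C)}$. For $H\le H'$ there are continuation morphisms of kernels, compatible with composition. For constant Hamiltonians these functors and morphisms are the $T_c$ and $\tau_c$.

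### Twisting

Let $P\to X$ be a fibration. For a contractible open set $U$, regard $P|_U$ as an $\infty$-groupoid and set
$$\mathrm{Sh}(U;P)=\mathrm{Fun}(P|_U,\mathrm{Sh}(U)).$$
These categories glue to a category $\mathrm{Sh}(X;P)$. Equivalently, it consists of the sheaves of spectra on the étale $\infty$-topos over $X$ defined by $P$.

A twisted sheaf is thus locally a diagram of ordinary sheaves. Define $\mathcal T(X;P)$ and $\mathcal T_C(X;P)$ by imposing the usual conditions on every value of these local diagrams.

For $f:X'\to X$, give $X'$ the twist $f^*P$. Then $f^*$, $f_!$, and tensor product with an untwisted sheaf are defined valuewise, locally on $X$. They satisfy base change and the projection formula.

A section $\gamma$ of $P$ gives an evaluation functor $\gamma^*:\mathrm{Sh}(X;P)\to\mathrm{Sh}(X)$. Its left adjoint $\gamma_\sharp$ is given by left Kan extension. Both preserve colimits and commute with the preceding operations. For two sections, the formula for Kan extension gives
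$$\gamma'^*\gamma_\sharp F\simeq F\otimes\Sigma^\infty_+\mathrm{Path}(\gamma,\gamma'),\tag{1}$$
where paths are taken in the fibres of $P$.

We give all manifolds Riemannian metrics. Near the diagonal of $X\times X$, transport along short geodesics identifies the two pullbacks of $P$. Hence kernels supported near the diagonal act on twisted sheaves, functorially in the kernel.

## 3. Proof of (c)⇒(a)

A non-torsion morphism remains non-torsion on $M\times\mathbb T^r$, as one sees by restricting to a slice. It therefore suffices to prove the following for a closed manifold $X$: if $A\cap\varphi(B)=\emptyset$, then every $f:F\to G$ with $F\in\mathcal T_A(X;P)$ and $G\in\mathcal T_B(X;P)$ is torsion.

Define an untwisted object $\mathcal H(F,G)\in\mathcal T(X)$ by
$$\mathrm{Hom}(Y,\mathcal H(F,G))=\mathrm{Hom}(Y\star F,G).$$
Over a ball $U$, it is the limit over $P|_U$ of the ordinary internal Homs of the values of $F$ and $G$. By (F2),
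$$\mathcal H(F,G)\in\mathcal T_{B-A}(X),\qquad \mathrm{Hom}(F,T_cG)=\mathrm{Hom}(1_{X\times[0,\infty)},T_c\mathcal H(F,G)).\tag{2}$$
The difference of two disjoint compact sets misses the zero section. So (2) and (F2) prove the separation theorem for twisted sheaves.

By subdividing time, write $\varphi$ as a product of maps $\varphi_H$ that move base points very little. Each kernel is supported near the diagonal, so $\Phi_H$ acts on twisted sheaves. The microsupport statement of (F3) persists: to check it over a small ball, trivialize the twist over a larger ball and extend the values by zero.

If $|H|\le a$, the continuation maps factor $\tau_{2a}$ through $T_a\Phi_H$. Iterating, some $\tau_c(G)$ factors through an object $G'\in\mathcal T_{\varphi(B)}(X;P)$. Separation gives $\mathrm{Hom}(F,G')=0$, and therefore $\tau_cf=0$. ∎

## 4. Torsion gives a finite-dimensional vanishing statement

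In §§4–6 we assume that (b) fails and construct a stable displacement. Fix $R\ge1$ such that $|p|\le R$ on $B$.

### 4.1. Removing microsupport

Let $C\subset T^*M$ be compact, and take a covector outside $C$. Identify a small convex ball about its base point with $\mathbb R^n$, so that the covector is $(0,p_0)$. Put
$$N_s=\{|x|\le s,\ |p-p_0|\le s\}.$$
Choose $0<h\le1/4$ with $N_{4h}\cap C=\emptyset$. Then choose:

* a smooth family $\psi_u$, $u\in\mathbb R^n$, of diffeomorphisms of $M$ supported in the chart, with $\psi_u=\mathrm{id}$ for $u=0$ and for large $|u|$, and with $\psi_u(x)=x+u$ for $|x|,|u|\le1$;
* a smooth function $k:M\times\mathbb R^n\to[0,\kappa]$, supported in $N_{3h}$ and equal to $\kappa$ on $N_{2h}$, where $\kappa>0$ is so small that $|dk|\le h$.

We call $a=(\psi,k)$ a *$C$-letter*, and the interior of $N_h$ its *core*.

On the set
$$\{(x,t,u,v,t'):t'\ge t-\langle u,v\rangle+k(x,v)\}$$
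consider the maps $\alpha=(x,t)$ and $\beta=(\psi_u(x),t')$ to $M\times\mathbb R$. Define
$$W_a=\beta_!\alpha^*[n],$$
transporting the twist along the geodesic from $x$ to $\psi_u(x)$. This functor preserves colimits and commutes with convolution in $t$, hence with $T_c$ and $\tau_c$. It also acts on twisted sheaves with an additional parameter.

The following observation will be used repeatedly.

$(*)$ If $|u|>\sup|\partial_vk|$, the set of $v$ satisfying the defining inequality is homeomorphic to a closed half-space. Its compactly supported cohomotopy vanishes, so such $u$ contribute nothing.

In particular, if $k$ is replaced by a constant $c$, only $u=0$ contributes and the functor is $T_c$. Restriction to closed subsets, using $0\le k\le\kappa$, gives natural maps
$$\mathrm{id}\longrightarrow W_a\longrightarrow T_\kappa .$$

Choose countably many $C$-letters whose cores cover $T^*M\setminus C$. List them as $a_1,a_2,\dots$, with each occurring infinitely often. Set
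$$Q_C=\operatorname{colim}_jW_{a_j}\cdots W_{a_1}.$$
There is a natural map $\eta_C:\mathrm{id}\to Q_C$.

**Lemma 4.1.** *For every $F\in\mathcal T(M;P)$, we have $Q_CF\in\mathcal T_C(M;P)$.*

*Proof.* Let $(x_*,p)$ lie in the core of a letter $a$, and let $z_0=(x_*,t_*)$. Over the chart of $a$, the functor $W_a$ acts valuewise, so we may ignore the twist.

Take $\Sigma=\Sigma_z$ as in (F1), with the constant $h$ of the letter. For small $\epsilon$ and $z$ near $z_0$, its closure lies over $\{|x|<h\}$ and is disjoint from its vertical translate by $\kappa$. We claim that
$$\Gamma_c(\Sigma;F)\longrightarrow\Gamma_c(\Sigma;W_aF)\tag{3}$$
is zero for every $F$. Since $a$ occurs infinitely often, this gives $\Gamma_c(\Sigma;Q_CF)=0$, and (F1) proves the lemma.

By the projection formula,
$$\Gamma_c(\Sigma;W_aF)=\Gamma_c(F\otimes Y_k),\qquad Y_k=\alpha_!\beta^*1_\Sigma[n].$$
Define $Y_0$ and $Y_\kappa$ in the same way. We have maps $Y_0\to Y_k\to Y_\kappa$, and the first induces (3).

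The non-empty vertical slices of $\Sigma$ are intervals that are open below and closed above. Hence $Y_0$ is supported in $\overline\Sigma$, and $Y_\kappa$ in $\overline\Sigma-(0,\kappa)$. These supports are disjoint, so the composite $Y_0\to Y_\kappa$ is zero. It remains to show that $Y_k\to Y_\kappa$ is an isomorphism.

By $(*)$, only $|u|\le h$ contributes. Both sheaves therefore vanish outside $\{|x|\le2h\}$. On that set, again by $(*)$, we may replace $\psi_u(x)$ by $x+u$ for all $u$.

Fix such a point $(x,t)$, and compute the stalk by first integrating with $v$ fixed. The result is $\Gamma_c(\Sigma\cap H_v;1)$, where
$$H_v=\{(x',t'):t'\ge t-\langle x'-x,v\rangle+k(x,v)\}.$$
If $|v-p|\le h$, then $k(x,v)=\kappa$, so the two contributions agree.

Suppose that $|v-p|>h$. The set $\Sigma$ is a compact truncated cone with its base removed. The vector $(v-p,-\langle v,v-p\rangle)$ lies in $\mathcal C$ and is parallel to $\partial H_v$. Thus, if $H_v$ meets the truncated cone, it also meets its base. Both intersections are compact and convex, so $\Gamma_c(\Sigma\cap H_v;1)=0$. The same holds with $\kappa$ in place of $k$. This proves the isomorphism. ∎

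### 4.2. The action function

An *admissible word* $\mathbf a$ is a finite sequence of letters $(\psi^j,k_j)$, $1\le j\le J$, consisting of $A$-letters followed by $B$-letters. Let $W_{\mathbf a}$ be the composite of their functors, with the first letter applied first.

Put $d=nJ$ and $E=M\times\mathbb R^d\times\mathbb R^d$. For $(x,u,v)\in E$, define
$$x_0=x,\qquad x_j=\psi^j_{u_j}(x_{j-1}),\qquad e=x_J,$$
$$S_0=-\langle u,v\rangle,\qquad S=S_0+\sum_jk_j(x_{j-1},v_j).$$
The function $S-S_0$ is non-negative and bounded, with bounded derivatives.

Let $\gamma=\gamma(x,u)$ be the broken geodesic through $x_0,\dots,x_J$, smoothly parametrized by $[0,1]$. Write $\|\cdot\|$ for the maximal speed of a path. The family $\gamma$ has bounded derivatives, and $\|\gamma\|\le L|u|$ for some $L$ depending on the word.

Cover $M$ by finitely many small convex open balls $U_i$ of diameter less than $1/R$. Put
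$$V=\bigcup_iU_i\times U_i,\qquad O=\{(x,u,v)\in E:(x,e)\in V\}.$$
Let $\mathcal N\to O$ be the fibration of homotopies, with fixed endpoints, from $\gamma$ to the short geodesic joining $x$ to $e$. Spaces of paths in $M$ carry the $C^1$ topology. Let $\mathcal L$ be the local system of spectra $\Sigma_+^\infty\mathcal N$.

**Proposition 4.2.** *There are an admissible word and a regular value $T\in[2,3)$ of $S$ for which the restriction map*
$$H_c^*(O\cap\{S_0\le T\};\mathcal L)\longrightarrow H_c^*(O\cap\{S\le T\};\mathcal L)\tag{4}$$
*is zero.*

*Proof.* Let $P\to M\times M$ be the path fibration, and let $\gamma_V$ be its geodesic section over $V$. On the diagonal $\Delta$ this is the section $\gamma_\Delta$ of constant paths. Put
$$I=\Delta_!(\gamma_\Delta)_\sharp1_{M\times[0,\infty)}\in\mathcal T(M\times M;P).$$
Let the functors of §4.1 act on the second variable. Form the sequence $K_m=Q_B^mQ_AI$, whose transition map $K_m\to K_{m+1}$ is $Q_B^m$ applied to $\eta_B:Q_AI\to Q_BQ_AI$.

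For open $V'\subset V$, define
$$\mathsf H_{V'}(K)=t_!(\gamma_V^*K|_{V'\times\mathbb R}),\qquad \Pi_{V'}(K)=\operatorname{colim}_c\pi_*\mathrm{Hom}(1_{[0,\infty)},T_c\mathsf H_{V'}(K)).$$

*Step 1: $\operatorname{colim}_m\Pi_V(K_m)=0$.*

Let $U$ be a non-empty intersection of some of the $U_i$. Over $U\times M$, the twist is pulled back from the based path fibration of the second factor. Compactly supported integration over $U$ therefore gives a functor $K\mapsto K^U\in\widehat{\mathcal T}(M)$. It commutes with $Q_A$ and $Q_B$.

Since $U$ is contractible, $\gamma_V|_{U\times U}$ is homotopic to a section pulled back from the second factor. So $\mathsf H_{U\times U}$ factors through $K\mapsto K^U$, compatibly with $\tau_c$.

By Lemma 4.1, the morphism $Q_AI^U\to Q_BQ_AI^U$ goes from $\widehat{\mathcal T}_A$ to $\widehat{\mathcal T}_B$. It is torsion because (b) fails. Its image under $Q_B^m$ is then torsion too. Hence every transition map of $\Pi_{U\times U}(K_m)$ is zero.

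Intersections of sets $U_i\times U_i$ have the form $U\times U$. Step 1 follows by Mayer–Vietoris and induction on the number of sets.

*Step 2: passage to a finite word.*

Put $\mathcal L_\Delta=\gamma_\Delta^*(\gamma_\Delta)_\sharp1_M$. Adjunction gives
$$\mathrm{End}(I)=\Gamma(M;\mathcal L_\Delta),\qquad \mathsf H_V(I)=\Gamma(M;\mathcal L_\Delta)\otimes1_{[0,\infty)}.\tag{5}$$
Let $\omega:1_{[0,\infty)}\to\mathsf H_V(I)$ correspond to $\mathrm{id}_I$. By Step 1, for some $m$ and $c\geq 0$ the composite
$$1_{[-c,\infty)}\to1_{[0,\infty)}\xrightarrow{\omega}\mathsf H_V(I)\to\mathsf H_V(K_m)$$
is zero. The first arrow is an isomorphism at $t=2$. So the germ $\omega_2$ maps to zero in $\pi_0\mathsf H_V(K_m)_2$.

The object $K_m$ is an iterated sequential colimit, under $I$, of objects $W_{\mathbf a}I$ with $\mathbf a$ admissible. The functor $\mathsf H_V(\cdot)_2$ preserves colimits. Hence $\omega_2$ already dies in $\mathsf H_V(W_{\mathbf a}I)_2$ for some admissible word. The same holds for $\omega_T$ when $T$ is near $2$. By Sard's theorem we may choose such a $T\in[2,3)$ regular for $S$.

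By (5), every element of $\pi_*\mathsf H_V(I)_T$ has the form $b_*\omega_T$ for a graded endomorphism $b$ of $I$. By naturality of $\mathrm{id}\to W_{\mathbf a}$, all these elements die as well.

*Step 3: identification with (4).*

Base change gives
$$W_{\mathbf a}I\simeq(x,e,t)_!\,\gamma_\sharp1_{\{S\le t\}}[d].$$
Indeed, each intermediate $t$-variable is integrated over a compact interval. Replacing all $k_j$ by zero gives the same formula for $I$, with $S_0$ in place of $S$. Under these identifications, $I\to W_{\mathbf a}I$ is restriction from $\{S_0\le t\}$ to $\{S\le t\}$. By (1), applying $\pi_*\mathsf H_V(\cdot)_T$ gives (4), up to a shift. ∎

## 5. Realizing the vanishing

Fix the word and the level $T$ of Proposition 4.2.

**Proposition 5.1.** *There are $m\ge1$, $\varepsilon>0$, and the following smooth objects on $E\times\mathbb R^m$, whose last coordinate is denoted $z$:*

* *a map $g$ to $\mathbb R^{d+m}$, equal to $g_0=(u+\varepsilon v,z)$ outside a compact set;*
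* *a family of paths $\gamma'$, obtained from $\gamma$ by a compactly supported homotopy with fixed endpoints,*

*such that*
$$S>R\|\gamma'\|\quad\text{on }g^{-1}(0).\tag{6}$$

*Proof.* We use the usual description of twisted stable cohomotopy [CJ]. For a manifold with boundary $Y\subset O$, the group $H^d_c(Y;\mathcal L)$ is the colimit over $j$ of the sets of homotopy classes of compactly supported sections, over $Y\times\mathbb R^j$, of the fibrewise suspension $\Sigma^{d+j}(\mathcal N_+)$. Such a section projects to a map into $S^{d+j}$. Where this map avoids the base point $\infty$, the section also determines a section of $\mathcal N$.

*Step 1: a class to which (4) applies.*

Put $N=\{|u+\varepsilon v|\le\sqrt\varepsilon,\ S_0\le3\}$. The identity
$$\varepsilon S_0=|u|^2-\langle u,u+\varepsilon v\rangle$$
shows that $N$ is compact and that $|u|\le3\sqrt\varepsilon$ on $N$. For small $\varepsilon$ we therefore have $N\subset O$. Linear interpolation in normal coordinates at $x$ then gives a section $\nu_0$ of $\mathcal N$ over $N$. If $\varepsilon$ is small enough, all paths in these homotopies have speed less than $1/R$.

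Require also that $RL\sqrt\varepsilon<1$. Then
$$R\|\gamma\|\le RL\sqrt{\varepsilon S_0}<S_0\le S\quad\text{if }u+\varepsilon v=0\text{ and }S_0\ge1.\tag{7}$$

In any dimension $i$, let $c:\mathbb R^i\to S^i$ collapse the complement of the open ball of radius $\sqrt\varepsilon/2$ to $\infty$. Put $o=c(0)$. The pair $(\nu_0,c(u+\varepsilon v))$, extended by the base point outside $N$, defines a class in the source of (4).

Consequently, for some $j$, the section
$$\sigma_0=(\nu_0,c(u+\varepsilon v,z')),\qquad z'\in\mathbb R^j,$$
has a compactly supported null-homotopy $\sigma_s$ over $(O\cap\{S\le T\})\times\mathbb R^j$.

Choose a continuous function $b:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[3/2,\infty)$. Extend the homotopy $\sigma_{s\,b(S)}$ by $\sigma_0$ over $\{T\le S\le3\}$. Project it to the sphere, and extend by $c(u+\varepsilon v,z')$ everywhere else. This gives a homotopy
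$$\bar g_s:E\times\mathbb R^j\to S^{d+j},\qquad \bar g_0=c(u+\varepsilon v,z'),$$
which is stationary outside a compact set $K$.

Put $Z=\bar g_1^{-1}(o)$. By construction:

* $S>1$ on $Z$;
* $u+\varepsilon v=0$ on $Z\cap\{S\ge3/2\}$;
* on the open set $\Omega=\{S<3,\ \bar g_1\ne\infty\}$ there is a section $\nu$ of $\mathcal N$, equal to $\nu_0$ where $S\ge3/2$.

*Step 2: a vector-valued equation for $Z$.*

Put $m=j+1$ and $z=(z',w)$. View $S^{d+j}$ as the unit sphere in $\mathbb R^{d+m}$. The map
$$G_s=\exp(w)\,\bar g_s-o$$
has zero set $\bar g_s^{-1}(o)\times\{0\}$.

We have $G_0=\Theta\circ g_0$, where $\Theta(\zeta,w)=\exp(w)c(\zeta)-o$. The map $\Theta$ vanishes only at the origin and is a local homeomorphism there. We may orient the sphere so that its local degree is $1$. Then $\Theta$ is homotopic to the identity through maps vanishing only at the origin.

We can thus extend $G_s$ to $s\in[-1,1]$, with $G_{-1}=g_0$ and with constant zero set for $s\le0$. Choose a continuous function $b':E\times\mathbb R^m\to[-1,1]$ equal to $1$ on $K\times\{0\}$ and to $-1$ outside a compact set. Put $g=G_{b'}$.

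Away from $K\times\{0\}$, the zero set of $G_s$ is independent of $s$. Hence $g^{-1}(0)=Z\times\{0\}$. Also $g=g_0$ outside a compact set.

*Step 3: the paths.*

The set $Z\cap\{S\le2\}$ is a compact subset of $\Omega$. Choose a cutoff function with compact support in $\Omega\times\mathbb R$, equal to $1$ on $(Z\cap\{S\le2\})\times\{0\}$. Obtain $\gamma'$ from $\gamma$ by following the homotopy $\nu$ for the time given by this cutoff.

We check (6) on $Z\times\{0\}$.

* If $S\le2$, then $\gamma'$ is a short geodesic with endpoints in $V$. So $R\|\gamma'\|<1<S$.
* If $S>2$ and $S_0\le3$, then $\gamma'$ is one of the paths of $\nu_0$. Again $R\|\gamma'\|<1<S$.
* If $S_0>3$, then $\gamma'=\gamma$ and (7) applies.

All modifications have compact support, and (6) is an open condition. We may therefore approximate $g$ and the homotopy of paths by smooth ones. ∎

## 6. Constructing the displacement

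### 6.1. Generating data

Let $X$ be a closed manifold. A *datum* on $X\times\mathbb R^k$ consists of a smooth function $S(x,\xi)$ and a smooth family of paths $\gamma(x,\xi,s)$ in $X$, $s\in[0,1]$, starting at $x$. We require that $\partial_\xi(S-q)$, $\partial_\xi\gamma$ and $\partial_s\gamma$ be bounded, for some non-degenerate quadratic form $q$ on $\mathbb R^k$. Put $e=\gamma(\cdot,\cdot,1)$.

For compact $A,B\subset T^*X$, a *link* is a point $(x,\xi)$ together with covectors $p\in A$ over $x$ and $p'\in B$ over $e(x,\xi)$, such that
$$dS+e^*p'=(p,0)\quad\text{at }(x,\xi).\tag{8}$$

**Lemma 6.1.** *If some datum has no links, then $(A,B)$ is stably displaceable.*

*Proof. Cutting off.* Let $\chi:\mathbb R^k\to[0,1]$ have compact support and equal $1$ near $0$. Put $\chi_\lambda(\xi)=\chi(\xi/\lambda)$. Replace the datum by
$$q+\chi_\lambda(S-q),\qquad\gamma(x,\xi,\chi_\lambda(\xi)s).$$
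Since $|S-q|=O(1+|\xi|)$, the derivative bounds are uniform in $\lambda\ge1$. By (8), $|dq(\xi)|$ is uniformly bounded at any link. For large $\lambda$, every link thus lies where the datum is unchanged, so there are none. We may therefore assume that $S=q$ and the paths are constant outside a compact set.

*Euclidean stabilization.* Fix an embedding $\iota:X\to\mathbb R^{k'}$ and put $r=k+k'$. Write $\gamma_s=\gamma(x,\xi,s)$ and set
$$j_s(x,\xi)=(\gamma_s,\ \xi,\ \iota(x)-\iota(\gamma_s))\in X\times\mathbb R^r.$$
Each $j_s$ is an embedding, since $(\iota(x),\xi)$ is recovered smoothly from its value. It is the standard inclusion for $s=0$ and outside a compact set. Extend $j_s$ to a compactly supported ambient isotopy $\Psi_s$. Extend $S-q$ to a compactly supported function $f$ on $X\times\mathbb R^r$.

Let $\varphi_s$ be fibre translation by $-s\,df$, followed by the cotangent lift of $\Psi_s$. This is a Hamiltonian isotopy. In $T^*\mathbb R^r$, consider the transverse Lagrangian planes
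$$L_0=\operatorname{graph}(-dq)\times T_0^*\mathbb R^{k'},\qquad L_1=0_{\mathbb R^r}.$$
The set $\varphi_1(A\times L_0)$ consists of the covectors $\zeta$ along $j_1$ with $j_1^*\zeta=(p,0)-dS$ for some $p\in A$. An intersection with $B\times L_1$ would be a link. So these two sets are disjoint.

The Hamiltonian of $\varphi_s^{-1}$ is supported over a compact subset of $X\times\mathbb R^r$. The part of $B\times L_1$ over that subset is compact. Cutting off the Hamiltonian away from the trace of this part gives a compactly supported Hamiltonian diffeomorphism $\varphi$ with
$$(A\times L_0)\cap\varphi(B\times L_1)=\emptyset.\tag{9}$$

*Passing to a torus.* Choose a Morse function $h$ on $\mathbb T^r$, with disjoint Morse charts. In each chart, the graph of $dh$ and the zero section are transverse Lagrangian planes. Choose a linear symplectic map taking $(L_0,L_1)$ to this pair.

Compose it with $(y,\eta)\mapsto(\lambda^{-1/2}y,\lambda^{1/2}\eta)$. The pair becomes the graph of $\lambda\,dh$ and the zero section. For large $\lambda$, the support of the transported isotopy generating $\varphi$ lies over the Morse chart.

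Apply these isotopies in all the charts. The resulting image of $B\times0_{\mathbb T^r}$ misses $A\times\operatorname{graph}(\lambda\,dh)$. Inside the charts this is (9), and outside them $dh\ne0$. Finally, $A\times\operatorname{graph}(\lambda\,dh)$ is the image of $A\times0_{\mathbb T^r}$ under a compactly supported Hamiltonian diffeomorphism. ∎

For a smooth path of data $(\gamma_\theta,S_\theta)$, with uniform bounds and smoothly varying forms $q_\theta$, define the *rate* at a link to be
$$\partial_\theta S_\theta+\langle p',\partial_\theta e_\theta\rangle.$$

**Lemma 6.2.** *Suppose a piecewise smooth path of data goes from $(\gamma,S)$ to $(\gamma,S+\delta)$, where $\delta>0$, and has rate $\le0$ at every link. Then $(A,B)$ is stably displaceable.*

*Proof.* Parametrize the path by $[0,1]$ so that it is stationary near its ends and corners. Subtracting $\delta\theta$ from $S_\theta$ gives a smooth loop with rate at most $-\delta$ at every link.

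Traverse this loop twice. The positive and negative eigenbundles of $q_\theta$ over the circle are then trivial. A loop of linear changes of $\xi$ makes $q_\theta$ constant. By the $\xi$-component of (8), this does not change the rates at links.

The function $S_\theta(x,\xi)$ and the paths $(\gamma_\theta,\theta)$ now form a datum over $X\times S^1$. Consider a link from $A\times0_{S^1}$ to $B\times0_{S^1}$. It is a link of some $(\gamma_\theta,S_\theta)$, and the $d\theta$-component of (8) says that its rate is zero. So no such link exists, and Lemma 6.1 applies. ∎

### 6.2. Two preparatory facts

Return to the admissible word of §4, with its $S_0$, $S$ and $\gamma$.

**Lemma 6.3.** *For $\theta\in[0,1]$, at every link of $(\gamma,S_0+\theta(S-S_0))$ we have $S=S_0$.*

*Proof.* Put $p_J=p'$ and define covectors $p_j$ over $x_j$ by
$$p_{j-1}=(\psi^j_{u_j})^*p_j+\theta\,\partial_xk_j(x_{j-1},v_j).$$
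By the chain rule, (8) is equivalent to
$$p_0=p,\qquad u_j=\theta\,\partial_vk_j(x_{j-1},v_j),\qquad v_j=\langle p_j,\partial_u\psi^j_{u_j}(x_{j-1})\rangle.$$

For each $j$ there are two possibilities.

If $(x_{j-1},v_j)\notin\operatorname{supp}k_j$, then $u_j=0$, $k_j=0$, and $(x_j,p_j)=(x_{j-1},p_{j-1})$.

Otherwise, in the chart of the letter,
$$|u_j|\le h,\qquad x_j=x_{j-1}+u_j,\qquad p_j=v_j,\qquad|p_{j-1}-v_j|\le h.$$
Both $(x_{j-1},p_{j-1})$ and $(x_j,p_j)$ then lie in $N_{4h}$. This set misses $A$ for an $A$-letter, and misses $B$ for a $B$-letter.

Forward induction from $(x_0,p_0)\in A$ excludes the second possibility for all $A$-letters. Backward induction from $(x_J,p_J)\in B$ excludes it for all $B$-letters. ∎

**Lemma 6.4.** *On $M\times\mathbb R^k$, let $f$ be a continuous function that differs from a quadratic form $q$ by a bounded function. Let $g$ be a continuous map equal to a linear map $g_0$ outside a compact set. Suppose that $q$ is positive definite on $\ker g_0$ and that $f>0$ on $g^{-1}(0)$. Then, for large $\Lambda$, the form $q+\Lambda|g_0|^2$ is positive definite and $f+\Lambda|g|^2>0$ everywhere.*

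*Proof.* Compactness of the unit sphere gives $\Lambda_0$ such that $q+\Lambda_0|g_0|^2$ is positive definite. The set $\{f+\Lambda_0|g|^2\le0\}$ is then compact, and $g$ does not vanish on it. Increasing $\Lambda$ proves the second assertion. ∎

### 6.3. Proof of (a)⇒(b)

Take $g$, $g_0$ and $\gamma'$ from Proposition 5.1, and put $\xi=(u,v,z)$. Outside a compact set, $z=0$ on $g^{-1}(0)$. So for small $\mu>0$ the function
$$S'=S-\mu|z|^2$$
still exceeds $R\|\gamma'\|$ on $g^{-1}(0)$. Its quadratic part
$$q=-\langle u,v\rangle-\mu|z|^2$$
is non-degenerate of index $d+m$, and is positive definite on $\ker g_0$.

By Lemma 6.4, there is $\lambda>0$ such that $q+\lambda^2|g_0|^2$ is positive definite and
$$S'+\lambda^2|g|^2>R\|\gamma'\|\quad\text{everywhere}.\tag{10}$$

Introduce a new variable $y\in\mathbb R^{d+m}$. Choose a smooth compactly supported function $\chi(y)$ with $\chi(0)=1$ and $\lambda\sup|d\chi|\,\sup|g-g_0|<1$. For $\theta\in[0,1]$, set
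$$Y_\theta=y+\theta\lambda\bigl(g_0+\chi(y)(g-g_0)\bigr).$$
Then $\partial_yY_\theta$ is invertible. Put
$$\widetilde S=S'+|Y_1|^2,\qquad\widetilde q=q+|y+\lambda g_0|^2.$$
The difference $\widetilde S-\widetilde q$ is bounded, with bounded derivatives.

By (10), for small $\delta>0$ the function $\widetilde S-R\|\gamma'\|-\delta-\delta|\xi|^2$ is positive on $\{y=0\}$, and its quadratic part is positive definite there. Apply Lemma 6.4 again, now to the linear map $y$. We obtain a form $q_1=\delta|\xi|^2-\Lambda|y|^2$ such that
$$\widetilde S-R\|\gamma'\|>q_1+\delta,\qquad\widetilde q\ge q_1.\tag{11}$$

Every convex combination of $\widetilde q$ and $q_1$ is non-degenerate. Indeed, it is positive definite on $\{y=0\}$, which has codimension $d+m$. It is also negative definite on a $(d+m)$-dimensional negative subspace of $\widetilde q$.

We now join $(\text{constant paths},\,q+|y|^2)$ to $(\text{constant paths},\,q+|y|^2+\delta)$ in six stages.

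1. **Grow the constant paths to $\gamma$**, using $s\mapsto\gamma(\theta s)$ and keeping the function fixed. At a link, the $v$-component of (8) gives $u=0$. There $\gamma$ is constant, so the rate is zero.

2. **Add $\theta(S-S_0)$ to the function**, arriving at $S'+|y|^2$. The rate is zero by Lemma 6.3.

3. **Deform $\gamma$ to $\gamma'$ with fixed endpoints.** Neither the function nor $e$ changes, so the rate is zero.

4. **Use the functions $S'+|Y_\theta|^2$**, arriving at $\widetilde S$. Their quadratic parts $q+|y+\theta\lambda g_0|^2$ are non-degenerate. Since $\partial_yY_\theta$ is invertible, the $y$-component of (8) gives $Y_\theta=0$. The rate $2\langle Y_\theta,\partial_\theta Y_\theta\rangle$ is therefore zero.

5. **Interpolate linearly from $\widetilde S$ to $q_1+\delta$**, while shrinking the paths by $s\mapsto\gamma'((1-\theta)s)$. The quadratic parts are non-degenerate, as shown above. Since $|p'|\le R$, the rate is at most
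$$q_1+\delta-\widetilde S+R\|\gamma'\|,$$
which is negative by (11).

6. **Deform $q_1$ to $q+|y|^2$ through non-degenerate forms**, keeping the constant $\delta$ and the constant paths. This is possible because both forms have index $d+m$. Every link has $(\xi,y)=0$, so the rate is zero.

At every stage the paths have bounded derivatives, and so does the difference between the function and its quadratic part. By Lemma 6.2, $(A,B)$ is stably displaceable. This completes the proof of the Theorem. ∎

## 7. Proofs of the corollaries

**Corollary 1.** One direction is (c)⇒(a) with trivial twist. For the other, take a morphism $f:F\to G$ as in (b).

If $A$ is the zero section, (2) turns $f$ into a non-torsion morphism $1_{M\times[0,\infty)}\to\mathcal H(F,G)$ from $\mathcal T_A(M)$ to $\mathcal T_B(M)$.

If $M$ is aspherical, its path fibration is equivalent to its universal covering $\pi$. Locally, $\pi_!F$ and $\pi_!G$ are direct sums of the branches of $F$ and $G$. They therefore lie in $\mathcal T_A(M)$ and $\mathcal T_B(M)$. The morphism $\pi_!f$ is non-torsion because $f$ is a retract of $\pi^*\pi_!f$. ∎

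**Corollary 2.** Path lifting identifies the based path spaces of $M$ and $M'$. It therefore identifies $\widehat{\mathcal T}(M)$ with $\widehat{\mathcal T}(M')$, compatibly with $\tau_c$ and the microsupport conditions. So condition (b) is the same for the two pairs. ∎

**Corollary 3.** We show that every $F\in\widehat{\mathcal T}_{A_1\cup A_2}$ lies in
$$\mathcal D=\widehat{\mathcal T}_{A_1}\oplus\widehat{\mathcal T}_{A_2}.$$
By twisted separation, the two summands are mutually orthogonal. Hence $\mathcal D$ is closed under shifts, extensions and colimits.

Choose $c>0$ and a $C^1$-small compactly supported function $H$ with $0\le H\le c$, equal to $0$ near $A_1$ and to $c$ near $A_2$. As in §3, we have continuation maps
$$F\to\Phi_HF\to T_cF,$$
and all three objects are microsupported in $A_1\cup A_2$.

The first cone has no microsupport in the interior of $\{H=0\}$. This is a local statement, so we may ignore the twist. The family $s\mapsto\Phi_{sH}F$ has microsupport in $\{\sigma=-\tau H\}$, where $\sigma$ is dual to $s$ [GKS]. Take a test set $\Sigma_z$ of (F1) at a point of that interior, with small diameter and small $h$. The estimates for tensor products and proper direct images [KS, 6.4.5 and 5.4.4] show that $s\mapsto\Gamma_c(\Sigma_z;\Phi_{sH}F)$ is a constant sheaf. So (F1) applies to the cone.

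Thus the first cone lies in $\widehat{\mathcal T}_{A_2}$. The same argument with $c-H$ puts the second in $\widehat{\mathcal T}_{A_1}$. It follows that the fibre of $\tau_{jc}(F)$ lies in $\mathcal D$ for every $j$. Since $\operatorname{colim}_jT_{jc}F=0$, the colimit of these fibres is $F$. Hence $F\in\mathcal D$.

A non-torsion morphism out of $F$ is non-torsion on one of its two summands. The first assertion now follows from the Theorem. For the second, apply the first in each argument of the pair, noting that disjoint sets are already displaced. ∎
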